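\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\MP}{\mathrm{MP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Black resonators in AdS$_5$]{Black resonators in five-dimensional anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the vacuum Einstein equations with negative cosmological constant in five dimensions, with the Einstein cylinder as conformal boundary. We prove the existence of black resonators, that is, black holes with a regular Killing horizon whose exterior is time-periodic but not stationary. Local bifurcation analysis yields infinitely many two-parameter families, which branch off the Myers--Perry family. A variational formulation shows that they have larger horizon area than the Myers--Perry black holes with the same mass and angular momentum. Arbitrarily many of them can share these two charges. We also obtain black resonators that are not small, as global constrained minimizers of mass, for every nonzero angular momentum below an explicit threshold.
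\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The vacuum Einstein equations in five dimensions,
\begin{equation}\label{einstein}
\mathrm{Ric}(g)=-4g,
\end{equation}
with the Einstein cylinder $\mathbb{R}\times\mathbb{S}^3$ as conformal boundary, are the basic model for gravitational waves confined by anti-de Sitter (AdS) asymptotics. Their known stationary black holes are the Myers--Perry--AdS metrics \cite{HHT}, called Myers--Perry metrics below. When the horizon rotates with angular velocity $\Omega>1$, waves can be amplified by the black hole and reflected back by the boundary \cite{HR,Mur}. Kunduri, Lucietti, and Reall \cite{KLR} predicted that new vacuum black holes, which break the rotational symmetry, branch off at the onset of this superradiant instability.

Such \emph{black resonators} were computed numerically by Dias, Santos, and Way \cite{DSW} in four dimensions and by Ishii and Murata \cite{IM} in five. Up to a change of variables, the ansatz of \cite{IM} is
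\begin{equation}\label{metric}
g=-\frac{FB}{x}\,dt^2+\frac{B}{4F}\,dx^2+\frac{x}{4}\Big[e^{2\chi+2\varphi}\sigma_1^2+e^{2\chi-2\varphi}\sigma_2^2+e^{-4\chi}(\sigma_3+2h\,dt)^2\Big].
\end{equation}
Here $F,B,h,\varphi,\chi$ depend on $x$ only, and $\sigma_j$ are the left-invariant forms on $SU(2)$ for which $\frac14\sum\sigma_j^2$ is the unit round metric. The coordinates corotate with the horizon. In the frame that does not rotate at infinity, a metric with $\varphi\not\equiv0$ oscillates in time. To our knowledge, the existence of vacuum black resonators has not been proved in any dimension.

The aim of this paper is to prove it for (\ref{einstein}). We follow the strategy that Bizo\'n, Hunik-Kostyra, and Pelinovsky \cite{BHP} used for the cubic conformal flow. They seek states that are stationary in a rotating frame, find the frequencies at which such states bifurcate from an eigenmode, and classify the branches as critical points of the energy under two constraints. In our problem the energy is the mass, and the constraints fix the horizon area and the angular momentum.

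The bifurcation frequencies are
\begin{equation}\label{Omega-n}
\Omega_n=\frac{n+3}{2},\qquad n\in\mathbb{N}.
\end{equation}
We prove in Theorem \ref{thm-exist} that \emph{each $\Omega_n$ gives rise to an analytic two-parameter family of black resonators, none of which has a Killing field that is timelike everywhere near infinity}. By Theorem \ref{thm-area}, \emph{these black holes have larger horizon area than the Myers--Perry black hole with the same mass and angular momentum}, whenever the latter exists. By Theorem \ref{thm-many}, \emph{there is no bound on the number of non-isometric vacuum black holes with the same mass and angular momentum}.

These results concern small black holes. Theorem \ref{thm-global} is not perturbative: \emph{for every angular momentum $0<J<J_*\approx 86$, there exist black resonators that are global constrained minimizers of mass in the class (\ref{metric}), including some that are lighter than every Myers--Perry black hole with this $J$}. Here the AdS radius and Newton's constant are equal to one.

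We do not treat four dimensions, where no reduction to ordinary differential equations is available. We also make no claim of dynamical stability. Black holes with $\Omega>1$ are linearly unstable once the symmetry is dropped \cite{GHIW}.

The closest rigorous constructions known to us involve matter fields and have stationary metrics. They are the Einstein--Klein--Gordon black holes bifurcating from Kerr \cite{CS}, the spherically symmetric hairy AdS black holes of \cite{Zheng}, and the AdS boson stars of \cite{CDK}. Growing modes of the Klein--Gordon equation on Kerr--AdS were obtained in \cite{Dold}.

Several of our steps come from the physics literature. The frequencies (\ref{Omega-n}) and the area comparison appear in the perturbative and numerical study \cite{IM}. The picture of a small black hole at the center of a nonlinear eigenmode is taken from \cite{Basu,DHS}. Black holes as extrema of mass go back to \cite{SW}, nonlocal mass functionals of our type to \cite{HS}, and the near-horizon instability criterion of Section \ref{sec-global} to \cite{DR}. We avoid degenerate horizons by means of Struwe's monotonicity trick \cite{Struwe}.\\

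{\bf Organization of the paper.} Section \ref{sec-prel} contains the reduced equations, a uniqueness result for the Myers--Perry metrics, and the computation of the Killing fields. The bifurcating families are constructed in Section \ref{sec-bif} and compared with the Myers--Perry family in Section \ref{sec-var}. Global minimizers are obtained in Section \ref{sec-global}.\\

{\bf Notations.} We write $\mathbb{N}=\{0,1,2,\dots\}$. A prime stands for $d/dx$, and a dot for the derivative $2\sqrt{F/B}\,d/dx$ with respect to the radial distance $\rho$ from the horizon. Constants in $\lesssim$ and $\cO(\cdot)$ may depend on the mode number $n$, but not on the small parameters.

\section{Preliminaries}\label{sec-prel}

The metric (\ref{metric}) is the general metric invariant under translations of $t$, left translations of $SU(2)$, and the involutions $(\sigma_1,\sigma_2)\mapsto-(\sigma_1,\sigma_2)$ and $(t,\sigma_2,\sigma_3)\mapsto-(t,\sigma_2,\sigma_3)$, written in the coordinate $x$ for which the $SU(2)$ orbits have volume $2\pi^2x^{3/2}$. The symmetry group is unimodular, so (\ref{einstein}) is equivalent to the Euler--Lagrange equations of the reduced action \cite{FT}. The equation lost by fixing $x$ follows from the Bianchi identity.

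A level set of $x$ has scalar curvature $2U/x+8xh^2\sinh^2(2\varphi)/(FB)$, where
\begin{equation}\label{U}
U=4e^{-2\chi}\cosh2\varphi-e^{-8\chi}-4e^{4\chi}\sinh^22\varphi=3-8\varphi^2-24\chi^2+\dots
\end{equation}
With $P=F/B$, the reduced Einstein--Hilbert Lagrangian is, up to a constant factor and a total derivative,
$$
B\Big[2x+\frac U3-P'-\frac43xP(\varphi'^2+3\chi'^2)\Big]+\frac{4x^2h^2\sinh^22\varphi}{3PB}+\frac{x^3e^{-4\chi}h'^2}{3B}.
$$
Define $k=x^3e^{-4\chi}h'/B$ and
\begin{equation}\label{V}
V(x,\varphi,\chi,k)=1-\frac U3+\frac{k^2e^{4\chi}}{3x^3}.
\end{equation}
Then the Einstein equations read
\begin{align}
F'&=B(2x+1-V),\label{eqF}\\
B'&=\tfrac43B\left(x\varphi'^2+3x\chi'^2+x^2h^2F^{-2}\sinh^22\varphi\right),\label{eqB}\\
h'&=Bke^{4\chi}x^{-3},\qquad k'=4x^2hF^{-1}\sinh^22\varphi,\label{eqh}\\
(xF\varphi')'&=\tfrac38BV_\varphi-x^2h^2F^{-1}\sinh4\varphi,\label{eqphi}\\
(xF\chi')'&=\tfrac18BV_\chi.\label{eqchi}
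\end{align}
They are invariant under $\varphi\mapsto-\varphi$ and under the time rescaling
\begin{equation}\label{scaling}
(F,B,h)\mapsto\lambda(F,B,h).
\end{equation}

We have $V\geq0$. Indeed, let $A_1,A_2,A_3$ be the three exponentials in (\ref{metric}), so that $A_1A_2A_3=1$ and $U=2\sum_{i<j}A_iA_j-\sum A_i^2$. This is symmetric in the $A_i$, so we may assume that $A_3$ is the smallest. Then
$$
U=4\sqrt{A_3}-A_3^2-(\sqrt{A_1}-\sqrt{A_2})^2\big[(\sqrt{A_1}+\sqrt{A_2})^2-2A_3\big]\leq4\sqrt{A_3}-A_3^2\leq3.
$$

\subsection{Black hole solutions}

A \emph{black hole solution} with horizon $a>0$ is a real solution of (\ref{eqF})--(\ref{eqchi}) on $(a,\infty)$, with $F,B>0$, that is analytic at $x=a$ and satisfies
\begin{gather}
F(a)=h(a)=0,\qquad F'(a)>0,\qquad B(a)>0,\label{bc-hor}\\
B\to1,\quad F/x^2\to1,\quad\varphi,\chi\to0,\quad h=\cO(1),\quad k=\cO(x)\quad\text{as }x\to\infty.\label{bc-inf}
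\end{gather}
The following lemma describes the two singular endpoints.

\begin{lemma}\label{lem-ends}
{\rm(i)} Prescribe complex values of $B,\varphi,\chi,k$ at $x=a>0$ with $B(2a+1-V)\neq0$. There is a unique local solution for which these functions and $(F,h,F\varphi',F\chi')/(x-a)$ are continuous at $a$. It is analytic in $x$, $a$, and the data.

{\rm(ii)} If a solution satisfies (\ref{bc-inf}), then $B$, $h$, $k$, $x^2+x-F/B$, $x^2\varphi$, and $x^2\chi$ are analytic functions of $1/x$ at infinity.
\end{lemma}

\begin{proof}
Consider a system
\begin{equation}\label{fuchs}
u_z=f(z,u,v),\qquad zv_z+\gamma v=f_0(u)+zf_1(z,u,v),\qquad\gamma\in\{1,2\},
\end{equation}
with analytic right-hand sides. Solutions continuous at $z=0$ are the fixed points of
$$
u=u(0)+\int_0^zf,\qquad v=\int_0^1\tau^{\gamma-1}(f_0+zf_1)(\tau z)\,d\tau .
$$
Near $(u(0),f_0(u(0))/\gamma)$ this is a contraction in the norm $\sup(|u|+\beta|v|)$, if first $\beta$ and then the range of $z$ are chosen small. This holds both for continuous functions on an interval and for holomorphic functions on a disk. Hence the continuous solution is unique, and it is analytic in $z$ and in all parameters.

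For (i), the equations have the form (\ref{fuchs}) with $z=x-a$, $\gamma=1$, $u=(B,\varphi,\chi,k)$, and $v=(F,h,xF\varphi',xF\chi')/z$.

For (ii), the right-hand side of (\ref{eqphi}) is $\cO(|\varphi|)$. Integrating twice and iterating gives $\varphi=\cO(x^{-1})$, then $\cO(x^{-2}\log x)$, and then $\cO(x^{-2})$. Thus $k$ is bounded. Since $V_\chi=\cO(|\chi|+|\varphi|^2+x^{-3})$, the same iteration gives $\chi=\cO(x^{-2})$. Now put
$$
z=1/x,\quad u=(B,h,k,x^2+x-F/B,xF\varphi',xF\chi'),\quad v=(x^2\varphi,x^2\chi).
$$
These functions have limits at $z=0$ and satisfy a system (\ref{fuchs}) with $\gamma=2$.
\end{proof}

For a black hole solution we can therefore define
\begin{equation}\label{charges}
m=\lim_{x\to\infty}(x^2+x-F/B),\qquad K=k(\infty),\qquad\Omega=h(\infty),
\end{equation}
and $B=1+\cO(x^{-4})$. In the normalization of \cite{GPP}, the mass is $3\pi m/8$, the sum of the two equal angular momenta is $J=\pi K/4$, and the horizon area is $2\pi^2a^{3/2}$. By (\ref{eqh}), $(hk)'\geq Bk^2e^{4\chi}x^{-3}$, so $\Omega K>0$ whenever $K\neq0$.

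The metric is regular at both ends. Near the horizon, $x$ is analytic in $\rho^2$, $h=\cO(\rho^2)$, and $FB/x=\kappa^2\rho^2+\cO(\rho^4)$ with $\kappa=F'(a)/\sqrt a$. In the coordinates $T=\rho\sinh\kappa t$, $Y=\rho\cosh\kappa t$ we have $\kappa\rho^2dt=Y\,dT-T\,dY$. Hence $g$ extends analytically through a bifurcate Killing horizon. At infinity, $g/x$ is analytic in $x^{-1/2}$, with boundary metric
$$
-dt^2+\tfrac14\left[\sigma_1^2+\sigma_2^2+(\sigma_3+2\Omega\,dt)^2\right].
$$
This is the Einstein cylinder, as one sees by shifting the Hopf angle by $2\Omega t$. After this shift, $g$ depends on $t$ through $\sigma_1^2-\sigma_2^2$ and has period $\pi/(2|\Omega|)$.

A \emph{black resonator} is a black hole solution with $K\neq0$ and $\varphi\not\equiv0$.

\subsection{Myers--Perry black holes}

Put $y=xe^{2\chi}$, $c=xe^{-4\chi}$, and $Z=\sqrt{FB}\,e^{-2\chi}$. The Myers--Perry metrics with equal angular momenta \cite{HHT} are the solutions with $\varphi=0$ and
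\begin{equation}\label{MP}
c=y+\frac by,\qquad\frac{\dot y^2}{4}=Z^2=\frac{(y^2+b)(1+y)}{y}-\mu,\qquad h=\Omega-\frac{K}{2(y^2+b)},
\end{equation}
where $K^2=4\mu b$ and $m=\mu+b/3$. Let $s=e^{-2\chi(a)}\geq1$ and $K\geq0$. The horizon conditions give
\begin{equation}\label{MP-par}
K^2=4a^3(s^3-1)\Big(1+\frac as\Big),\quad m=as^2+\frac{a^2}{3}\Big(4s-\frac1{s^2}\Big),\quad\Omega=\frac{K}{2a^2s}.
\end{equation}
The first relation determines $s$, which increases with $K$ and decreases with $a$. The other two then define functions $m_{\MP}(a,K)$ and $\Omega_{\MP}(a,K)$. Direct differentiation gives
\begin{equation}\label{MP-law}
dm_{\MP}=\theta\,da+\tfrac23\Omega_{\MP}\,dK,\qquad\theta=F'(a)=\frac{2a+2s-s^4}{s^2}.
\end{equation}
Moreover, $\Omega_{\MP}^2=(1-s^{-3})(1+s/a)$, so $\Omega_{\MP}$ increases with $K$.

For fixed $K>0$, $\theta$ changes sign exactly once, at some $a=a_e(K)$. The black hole solutions correspond to $a>a_e$. The extremal solution $a=a_e$ has the least mass, which we denote by $m_e(K)$. Since $4(s^3-1)\leq s^6$ and $m\geq as^2$, every Myers--Perry black hole satisfies
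\begin{equation}\label{MP-bound}
K^2\leq m^3(1+m).
\end{equation}

The next lemma shows that the ansatz contains no other black holes with $\varphi\equiv0$.

\begin{lemma}\label{lem-unique}
Every black hole solution with $\varphi\equiv0$ is a Myers--Perry black hole.
\end{lemma}

\begin{proof}
We have $Z\dot y=2F(1+2x\chi')$ and $y\dot Z=x(F'+4xF\chi'^2-4F\chi')$. Differentiating these with the help of (\ref{eqF})--(\ref{eqchi}), we find that $k$ drops out:
\begin{equation}\label{U2-a}
(Z\dot y)^{\cdot}=Z\Big(8y+8-\frac{4c}{y}\Big),\qquad(y\dot Z)^{\cdot}=Z\Big(8y+\frac{2c}{y}\Big).
\end{equation}
Equation (\ref{eqB}) becomes
\begin{equation}\label{U2-b}
\ddot c+\frac{\dot c\dot y+2c\ddot y}{y}-\frac{c\dot y^2}{y^2}=\frac{\dot Z}{Z}\Big(\dot c+\frac{2c\dot y}{y}\Big).
\end{equation}
Define
$$
w=\frac{(yc-y^2)^{\cdot}}{yZ},\qquad G=yZ(\dot Z\dot y-Z\ddot y)=2yZ\dot Z\dot y-Z^2(8y^2+8y-4c).
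$$
Equations (\ref{U2-a}) and (\ref{U2-b}) give, respectively,
$$
\dot G=4Z^3w,\qquad\dot w=\frac{c+2y}{y^2Z^3}\,G .
$$
Hence $(Gw)^{\cdot}$ is a positive definite quadratic form in $(G,w)$.

At the horizon, $w$ is bounded and $G=0$. At infinity, $yc-y^2$ is analytic in $1/x$ by Lemma \ref{lem-ends}. So $w=\cO(x^{-3})$ and $G=\cO(\log x)$. Thus $Gw$ vanishes at both ends, and $G\equiv w\equiv0$.

It follows that $c=y+b/y$ for a constant $b$, and that $\dot y/Z$ is constant. The latter constant equals $2$ by (\ref{bc-inf}). The first equation in (\ref{U2-a}) now integrates to the formula for $\dot y^2$ in (\ref{MP}). Finally, (\ref{eqF}) forces $K^2=4\mu b$, and (\ref{eqh}) determines $h$.
\end{proof}

\subsection{Symmetries of black resonators}

We now check that the time dependence of a black resonator cannot be removed by a change of coordinates.

\begin{lemma}\label{lem-killing}
The Killing algebra of the exterior of a black resonator is $\mathbb{R}\partial_t\oplus\mathfrak{su}(2)$. No Killing field induces the time translation of the Einstein cylinder. If $|\Omega|>1$, every nonzero Killing field is spacelike on some open part of the conformal boundary. The number $|\Omega|$ is an isometry invariant.
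\end{lemma}

\begin{proof}
Let $X$ be a Killing field. The radial curves are geodesics, so $f=g(X,\partial_\rho)$ depends only on $(t,\omega)\in\mathbb{R}\times\mathbb{S}^3$. Killing and conformal Killing fields correspond to parallel sections of a smooth linear connection \cite{Geroch}. Therefore $X$ extends continuously to the bifurcation sphere, and smoothly to the boundary of $\bar g=e^{-2\rho}g$.

At the bifurcation sphere, $\partial_\rho=\sinh\kappa t\,\partial_T+\cosh\kappa t\,\partial_Y$, and so
$$
f=f_+(\omega)e^{\kappa t}+f_-(\omega)e^{-\kappa t}.
$$
On the other hand, $X$ is tangent to the conformal boundary and $\mathcal{L}_X\bar g=-2f\bar g$. The conformal factor of any conformal Killing field of the Einstein cylinder is bounded. Hence $f=0$.

Thus $X$ is tangent to the level sets of $x$ and commutes with $\partial_\rho$. It is a vector field on $\mathbb{R}\times\mathbb{S}^3$ that preserves all the induced metrics, and therefore also the boundary metric. The Killing algebra of the cylinder is $\mathbb{R}\oplus\mathfrak{so}(4)$. Subtracting an element of $\mathbb{R}\partial_t\oplus\mathfrak{su}(2)$, we may assume that $X=\sum X_j(t)e_j$, where $e_j$ is the frame dual to $\sigma_j$, $X_3$ is constant, and $(X_1,X_2)$ rotates with frequency $2\Omega\neq0$. This field preserves $\sum A_j\sigma_j^2$ only if
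$$
X_1(A_2-A_3)=X_2(A_3-A_1)=X_3(A_1-A_2)=0.
$$
Choose $x$ with $A_1\neq A_2$. Then $X_3=0$, and one of $X_1,X_2$ vanishes for all $t$. Hence $X=0$.

The time translation of the cylinder is $\partial_t-2\Omega e_3$, which is not in the algebra. For $\zeta\in\mathfrak{su}(2)$, the squared boundary norm of $\partial_t+\zeta$ has mean value $\Omega^2-1+|\zeta|^2$ over $\mathbb{S}^3$, and $\zeta\neq0$ itself is spacelike. Finally, decompose the central Killing field $\partial_t$ into its parts tangent and normal to the $SU(2)$ orbits. The ratio of their lengths tends to $|\Omega|$ at infinity.
\end{proof}

\section{Bifurcations from the eigenmodes}\label{sec-bif}

In a frame rotating with angular velocity $\nu$, AdS is the solution
\begin{equation}\label{ads}
F=x(1+x),\qquad B=1,\qquad h=\nu,\qquad k=\varphi=\chi=0.
\end{equation}
The linearization of (\ref{eqphi}) at (\ref{ads}) is
\begin{equation}\label{linear}
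\left(x^2(1+x)u'\right)'=2u-\frac{4\nu^2x}{1+x}\,u,
\end{equation}
and the linearization of (\ref{eqchi}) is the same equation with $\nu=0$. The bifurcation points are the values of $\nu$ for which (\ref{linear}) has a regular solution vanishing at infinity.

\begin{lemma}\label{lem-linear}
Equation (\ref{linear}) has a unique solution $u_\nu$ with $u_\nu=x+\cO(x^2)$ at $x=0$, and
$$
D(\nu):=u_\nu(\infty)=\frac{6}{\Gamma(3+2\nu)\Gamma(3-2\nu)}.
$$
In particular, $D(0)=3/2$. The positive zeros of $D$ are the points (\ref{Omega-n}), and they are simple.
\end{lemma}

\begin{proof}
The exponents at $x=0$ are $1$ and $-2$. With $z=x/(1+x)$ and $u=zf$, the equation becomes $z(1-z)f_{zz}+(4-3z)f_z-(1-4\nu^2)f=0$. Hence $u_\nu=z\,{}_2F_1(1-2\nu,1+2\nu;4;z)$, and Gauss's formula gives the value at $z=1$.
\end{proof}

Inserting a small black hole into (\ref{ads}) is a singular perturbation. We shoot from the horizon with the data
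\begin{equation}\label{data}
B(a)=1,\quad k(a)=2a^2\nu,\quad\varphi(a)=\frac{a\epsilon}{2},\quad\chi(a)=\frac{a\eta}{2}-\frac{a\nu^2}{6}.
\end{equation}
The parameters $\epsilon,\eta,\nu$ are allowed to be complex, so that uniform bounds also control the derivatives with respect to them. We write
$$
\xi=x-\frac a2,\qquad\chi_*=-\frac{\nu^2a^3}{6x^2},\qquad\varphi=\xi v_1,\qquad\chi=\chi_*+\xi v_2 .
$$
Then $v_1(a)=\epsilon$ and $v_2(a)=\eta$. This choice is dictated by the identities
\begin{equation}\label{inner-id}
\left(x(x-a)\xi'\right)'=2\xi,\qquad\left(x(x-a)\chi_*'\right)'=2\chi_*+\frac{2a^4\nu^2}{3x^3}.
\end{equation}

\begin{lemma}\label{lem-inner}
Fix $R>0$. There is $x_1>0$ such that, for $0<a<x_1$ and $|\epsilon|,|\eta|,|\nu|\leq R$, the solution with data (\ref{data}) exists on $[a,x_1]$ and satisfies
\begin{gather*}
|v_1'|\lesssim|\epsilon|,\qquad|v_2'|\lesssim1,\qquad|B-1|\lesssim x^2,\qquad|F'-1|\lesssim x,\\
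|k-2a^2\nu|\lesssim|\epsilon|^2x^4,\qquad|h-\nu(1-a^2/x^2)|\lesssim x-a,
\end{gather*}
with constants depending only on $R$.
\end{lemma}

\begin{proof}
Lemma \ref{lem-ends} provides a local solution. Consider the maximal interval $[a,\bar x)\subset[a,x_1]$ on which it exists and
\begin{equation}\label{boot}
|v_1|,|v_2|<R+1,\qquad|B-1|<x,\qquad|k-2a^2\nu|<x^3.
\end{equation}
On this interval $\varphi$, $\chi$, and $V$ are $\cO(x)$. By (\ref{eqF}) and (\ref{eqh}),
$$
F'=1+\cO(x),\qquad F=(x-a)(1+\cO(x)),\qquad h'=2a^2\nu x^{-3}+\cO(1).
$$
This gives the bounds on $F'$ and $h$, and $h/F=\cO(1/x)$. By (\ref{U}), equations (\ref{eqphi}) and (\ref{eqchi}) now read
$$
(xF\varphi')'=(2+\cO(x))\varphi,\qquad(xF\chi')'=2\chi+\frac{2a^4\nu^2}{3x^3}+\cO(x^2).
$$
Replacing $x-a$ by $F$ in either identity (\ref{inner-id}) produces an error $\cO(x^2)$. Since $(xF\xi^2v')'=\xi\big[(xF(\xi v)')'-(xF)'v\big]$, we obtain
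$$
(xF\xi^2v_1')'=\cO(x^3|v_1|),\qquad(xF\xi^2v_2')'=\cO(x^3).
$$
We integrate from $a$, where $F$ vanishes, and use $\xi\geq x/2$. The result is
\begin{equation}\label{gronwall}
|v_1'(x)|\lesssim\sup_{[a,x]}|v_1|,\qquad|v_2'(x)|\lesssim1.
\end{equation}
By Gronwall's inequality, $|v_1|+|v_1'|\lesssim|\epsilon|$.

In particular, $\varphi'$ and $\chi'$ are bounded. So (\ref{eqB}) gives $B'=\cO(x)$, and (\ref{eqh}) gives $k'=\cO(|\epsilon|^2x^3)$. For small $x_1$ these estimates strictly improve (\ref{boot}), and the solution extends to $x_1$.
\end{proof}

We next continue the solution to infinity. It is odd in $\epsilon$ in the component $\varphi$ and even in the others.

\begin{lemma}\label{lem-shoot}
Fix $n\in\mathbb{N}$. There are $a_0,\delta>0$ such that, for $0<a<a_0$ and $|\epsilon|,|\eta|,|\nu-\Omega_n|<\delta$, the solution exists on $[a,\infty)$ and $F,B\neq0$ for $x>a$. The quantities
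$$
\Phi=\varphi(\infty)/\epsilon,\qquad\Psi=\chi(\infty),\qquad B(\infty),\qquad h(\infty)
$$
are analytic in $a$, holomorphic in $(\epsilon^2,\eta,\nu)$, and uniformly bounded. At $\epsilon=\eta=0$, uniformly in $\nu$ as $a\to0$,
\begin{equation}\label{limits}
\Phi\to D(\nu),\quad\Psi\to0,\quad\partial_\eta\Psi\to\tfrac32,\quad B(\infty)\to1,\quad h(\infty)\to\nu .
\end{equation}
\end{lemma}

\begin{proof}
Take $R=\Omega_n+2$ and any sequence $a\to0$. By Lemma \ref{lem-inner}, the equations, and Montel's theorem, a subsequence of solutions converges locally uniformly in $x\in(0,x_1]$ and in the parameters. The limit is a holomorphic family of solutions that obeys the bounds of Lemma \ref{lem-inner} with $a=0$.

For $\epsilon=\eta=0$ the limit has $\varphi=k=0$ and $h=\nu$. Equation (\ref{eqchi}) then has the form $(xF\chi')'=(2+\cO(x))\chi$. So $v_2$ satisfies the first inequality in (\ref{gronwall}), and $v_2(0)=0$. Thus $\chi=0$, and the limit is (\ref{ads}). The derivatives $\partial_\epsilon\varphi$ and $\partial_\eta\chi$ of the limit at $\epsilon=\eta=0$ solve the linearized equations. By Cauchy's estimate they equal $x+\cO(x^2)$, so they are $u_\nu$ and $u_0$.

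These limits do not depend on the subsequence. Hence the solution is as close as we wish to (\ref{ads}) on $[x_1,x_2]$, for any fixed $x_2$, provided that $a,\epsilon,\eta$ are small.

For $x\geq x_2\geq1$, suppose that the five quantities
$$
|F/x^2-1|,\quad|B-1|,\quad|\varphi|,\quad|\chi|,\quad|h-\nu|
$$
are at most $1/2$, and that $k$, $xF\varphi'$, $xF\chi'$ are at most $1$ in modulus at $x_2$. Then (\ref{eqh})--(\ref{eqchi}) show that $k$, $xF\varphi'$, and $xF\chi'$ are $\cO(x)$. Consequently
$$
B',h',\varphi',\chi'=\cO(x^{-2}),\qquad F'=2xB+\cO(1),
$$
with constants independent of $x_2$. For large $x_2$, and data at $x_2$ close to (\ref{ads}), the five quantities therefore stay below $1/4$. So the solution is global, $F/x^2\to B(\infty)$, and $B,h,\varphi,\chi$ reach their limits at the uniform rate $\cO(1/x)$. Analyticity and (\ref{limits}) follow from this uniform convergence and Lemma \ref{lem-linear}. The quotient $\Phi$ is bounded by the Schwarz lemma.
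\end{proof}

Dividing $\varphi(\infty)$ by $\epsilon$ removes the trivial branch, as in the Crandall--Rabinowitz theorem \cite{CR}. This leads to the existence result.

\begin{theorem}\label{thm-exist}
Fix $n\in\mathbb{N}$. There are $a_n,\epsilon_n>0$ and a family of black hole solutions, analytic in $(a,\epsilon)\in(0,a_n)\times(-\epsilon_n,\epsilon_n)$, with horizon $a$, with $\varphi(a)=a\epsilon/2$, and with $|\Omega-\Omega_n|<1/4$. It consists of Myers--Perry black holes for $\epsilon=0$ and of black resonators for $\epsilon\neq0$. The quantities $K$ and $\Omega$ are analytic in $\epsilon^2$. As $(a,\epsilon)\to0$, we have $\Omega\to\Omega_n$ and
\begin{equation}\label{expansion}
K|_{\epsilon=0}=2a^2(\Omega_n+o(1)),\qquad\frac{\partial K}{\partial(\epsilon^2)}=c_n+o(1),\qquad\frac{\partial\Omega}{\partial(\epsilon^2)}=\cO(1),
\end{equation}
where $c_n=16\,\Omega_n\int_0^\infty x(1+x)^{-1}u_{\Omega_n}^2\,dx>0$.
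\end{theorem}

\begin{proof}
We solve $\Phi=\Psi=0$ for $(\nu,\eta)$. Consider the point $(\epsilon,\eta,\nu)=(0,0,\Omega_n)$. By (\ref{limits}) and Cauchy's estimates, as $a\to0$ the value of $(\Phi,\Psi)$ there tends to zero, and
$$
\partial_\nu\Phi\to D'(\Omega_n)\neq0,\qquad\partial_\nu\Psi\to0,\qquad\partial_\eta\Psi\to\tfrac32 .
$$
All first and second derivatives in $(\epsilon^2,\eta,\nu)$ are bounded uniformly in $a$. So the implicit function theorem applies on a neighborhood independent of $a$. It gives a locally unique solution $(\nu,\eta)$, which is analytic in $a$, holomorphic and uniformly bounded for $\epsilon^2$ in a fixed disk, and tends to $(\Omega_n,0)$ as $(a,\epsilon)\to0$. It is real for real $\epsilon$.

After the rescaling (\ref{scaling}) with $\lambda=1/B(\infty)$, conditions (\ref{bc-hor}) and (\ref{bc-inf}) hold. The angular velocity is the ratio $h(\infty)/B(\infty)$ of Lemma \ref{lem-shoot}. It is holomorphic in $\epsilon^2$, uniformly bounded, and tends to $\Omega_n$.

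The iteration in the proof of Lemma \ref{lem-ends}(ii) is uniform in $a$ and in complex $\epsilon$. With the Schwarz lemma it gives $|\varphi|\lesssim|\epsilon|x^{-2}$ for $x\geq x_1$. By (\ref{eqh}),
$$
K=2a^2\nu+\epsilon^2I,\qquad I=\int_a^\infty\frac{4x^2h\sinh^22\varphi}{\epsilon^2F}\,dx .
$$
The integrand is uniformly $\cO(\min\{x^3,x^{-4}\})$. Hence $I$ is holomorphic in $\epsilon^2$ and uniformly bounded, and $I\to c_n$ by dominated convergence. Cauchy's estimates now give (\ref{expansion}).

In particular, $K>0$ after decreasing $a_n$ and $\epsilon_n$. For $\epsilon\neq0$ we have $\varphi(a)\neq0$. For $\epsilon=0$ we have $\varphi\equiv0$, and Lemma \ref{lem-unique} applies.
\end{proof}

\begin{rem}
Since $\Omega>5/4$ on these families, Lemma \ref{lem-killing} shows that the black resonators have no Killing field that is timelike everywhere near infinity. It also shows that resonators with different $n$ are not isometric. There is no conflict with the rigidity theorem \cite{HIW}, which derives a rotational symmetry from the assumption of stationarity.
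\end{rem}

\begin{rem}
For $n=0$, the eigenmode is $u_{3/2}=x(1+x)^{-3}$. The range of $\epsilon$ in Theorem \ref{thm-exist} does not shrink as $a\to0$. The family thus includes solutions whose angular momentum is carried almost entirely by the wave outside the horizon.
\end{rem}

\section{Variational characterization of the bifurcating states}\label{sec-var}

Fix $a$ and $K$. Given functions $\varphi,\chi,p$ on $(a,\infty)$ that decay at infinity, define
\begin{equation}\label{kinetic}
\cT=\frac43x(\varphi'^2+3\chi'^2)+\frac{p^2}{12x^2},\qquad k=K-\int_x^\infty p\sinh2\varphi,
\end{equation}
and $B=\exp(-\int_x^\infty\cT)$. The mass functional is
\begin{equation}\label{mass}
\cM_a=a^2+a+\int_a^\infty\big[(1-B)(2x+1)+BV\big]\,dx,
\end{equation}
and its integrand is nonnegative. We also define
\begin{equation}\label{Fh}
F(x)=\int_a^xB(2x+1-V),\qquad h(x)=\int_a^xBke^{4\chi}x^{-3}.
\end{equation}
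Then $\cM_a=\lim_{x\to\infty}(x^2+x-F)$. A black hole solution fits these definitions with
\begin{equation}\label{p}
p=4x^2hF^{-1}\sinh2\varphi,
\end{equation}
and for it $\cM_a=m$.

\begin{lemma}\label{lem-variation}
For variations of $\varphi,\chi,p,K$ at fixed $a$,
\begin{equation}\label{variation}
\delta\cM_a=\frac23h(\infty)\,\delta K+\int_a^\infty\Big[F\,\delta\cT+B(V_\varphi\delta\varphi+V_\chi\delta\chi)-\frac23h\,\delta(p\sinh2\varphi)\Big]dx .
\end{equation}
Where $F>0$, the Euler--Lagrange equations at fixed $K$ are equivalent to (\ref{p}) together with (\ref{eqF})--(\ref{eqchi}). Along the families of Theorem \ref{thm-exist} at fixed $a$,
\begin{equation}\label{first-law}
dm=\tfrac23\,\Omega\,dK .
\end{equation}
\end{lemma}

\begin{proof}
We have $\delta B=-B\int_x^\infty\delta\cT$. By Fubini's theorem, the contribution of $\delta B$ is $\int F\,\delta\cT$. Next, $BV_k=\frac23h'$, $h(a)=0$, and $\delta k'=\delta(p\sinh2\varphi)$. Integrating $BV_k\,\delta k$ by parts yields the two terms containing $h$.

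Variation of $p$ gives (\ref{p}). Variations of $\varphi$ and $\chi$ then give (\ref{eqphi}) and (\ref{eqchi}). The remaining equations are the definitions of $F,B,h,k$.

For the families of Theorem \ref{thm-exist}, the uniform decay bounds pass to the $\epsilon$-derivatives by Cauchy's estimates. The boundary terms $xF\varphi'\delta\varphi$ and $xF\chi'\delta\chi$ vanish at both ends. So the integral in (\ref{variation}) is zero, which proves (\ref{first-law}).
\end{proof}

Let $K_0(a)$ be the value of $K$ at $\epsilon=0$. By (\ref{MP-par}) and (\ref{expansion}), the Myers--Perry black hole at this point has mass $a+\cO(a^2)$. Hence
\begin{equation}\label{m-family}
m=a+\cO(a^2)+\frac23\int_{K_0}^K\Omega\,dK .
\end{equation}
The following theorem shows that the bifurcating states lie below the Myers--Perry family in the constrained problem.

\begin{theorem}\label{thm-area}
After decreasing $a_n$ and $\epsilon_n$, every black resonator of Theorem \ref{thm-exist} satisfies $m<m_{\MP}(a,K)$. Every Myers--Perry black hole with the same $m$ and $K$ has strictly smaller horizon area.
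\end{theorem}

\begin{proof}
Fix $a$. By (\ref{expansion}), we can use $K\geq K_0$ as the parameter on the branch, and $d\Omega/dK=\cO(1)$. On the Myers--Perry branch, as long as $\Omega_{\MP}\leq\Omega_n+1$, the formula for $\Omega_{\MP}^2$ gives $s=1+\cO(a)$ and $ds/d\Omega_{\MP}=\cO(a)$. Since $K=2a^2s\,\Omega_{\MP}$, in this range
$$
\frac{\partial\Omega_{\MP}}{\partial K}=\frac{1+\cO(a)}{2a^2}.
$$
The two branches meet at $K_0$. Also, $\Omega_{\MP}$ is increasing, whereas $\Omega<\Omega_n+1$. Hence $\Omega<\Omega_{\MP}(a,K)$ for all $K>K_0$. Integrating (\ref{first-law}) and (\ref{MP-law}) gives $m<m_{\MP}(a,K)$.

Suppose that a Myers--Perry black hole with horizon $a_+\geq a_e(K)$ has the same $m$ and $K$. By (\ref{MP-bound}), $K=\cO(m^{3/2})$, and so $a=m(1+o(1))$ by (\ref{m-family}). The value of $s$ at $(a,K)$ therefore satisfies
$$
s^3\leq1+\frac{K^2}{4a^3}\leq\frac54+o(1).
$$
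Thus $\theta>0$ there, that is, $a>a_e(K)$. The function $m_{\MP}(\cdot,K)$ increases on $[a_e,\infty)$, and $m_{\MP}(a_+,K)=m<m_{\MP}(a,K)$. Hence $a_+<a$.
\end{proof}

The families with different $n$ overlap in the plane of charges.

\begin{theorem}\label{thm-many}
For every $N\geq1$ there are $C,m_0>0$ with the following property. If $0<m<m_0$ and $Cm^2\leq K\leq m/C$, then there are at least $N$ pairwise non-isometric black resonators with the charges $(m,K)$ and with $\Omega>1$.
\end{theorem}

\begin{proof}
Fix $n<N$ and let $a\in[m/2,2m]$. For large $C$ and small $m_0$ we have $K_0(a)<Cm^2\leq K$, and $K$ is small. By (\ref{expansion}), there is a unique $\epsilon\in(0,\epsilon_n)$ for which the $n$th family has the prescribed $K$, and it depends continuously on $a$. By (\ref{m-family}), the mass of this solution is $a+\cO(m^2+m/C)$. This is less than $m$ at $a=m/2$ and greater than $m$ at $a=2m$, so it equals $m$ for some $a$. The resulting $N$ resonators have different values of $\Omega$, and Lemma \ref{lem-killing} applies.
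\end{proof}

\begin{rem}
By (\ref{MP-bound}), no Myers--Perry black hole exists in the part of this region where $K^2>m^3(1+m)$.
\end{rem}

\section{Global constrained minimizers}\label{sec-global}

We now fix an arbitrary $K>0$ and minimize (\ref{mass}). To make the functional lower semicontinuous, we treat $B$ as an independent unknown.

A \emph{configuration} on $(a,\infty)$ consists of a nondecreasing function $B$ with values in $[0,1]$ and $B(\infty)=1$, and of functions $\varphi,\chi\in H^1_{\rm loc}$ and $p\in L^2_{\rm loc}$, defined on the interior of $\{B>0\}$. On this set we require
\begin{equation}\label{relaxed}
d\log B\geq\cT\,dx
\end{equation}
in the sense of measures. We also require that $\varphi,\chi\to0$ at infinity and that $p\sinh2\varphi$ be integrable there. We keep the definitions (\ref{kinetic})--(\ref{Fh}), with $BV=0$ where $B=0$, and set
$$
M(a)=\inf\cM_a .
$$
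The choice $B=1$, $\varphi=\chi=p=0$ shows that $M(a)<\infty$. Clearly $M(a)\geq a^2+a$. Every black hole solution with horizon $a$ and charges $(m,K)$ satisfies $m\geq M(a)$.

\begin{lemma}\label{lem-min}
For every $a>0$ the infimum is attained. For a minimizer and every $b>a$,
\begin{equation}\label{monotone}
0\leq M(b)-M(a)\leq F(b)\leq(2b+1)(b-a)B(b).
\end{equation}
In particular, $M$ is nondecreasing and locally Lipschitz.
\end{lemma}

\begin{proof}
Take a minimizing sequence. By monotonicity of $B$,
$$
(1-B(x))(x^2+x-a^2-a)\leq\cM_a .
$$
So $\int_x^\infty\cT\leq-\log B(x)\lesssim x^{-2}$ for large $x$, uniformly along the sequence. The Cauchy--Schwarz inequality on dyadic intervals then gives
$$
|\varphi|+|\chi|\lesssim x^{-1},\qquad\int_x^\infty|p\sinh2\varphi|\lesssim x^{-1/2}.
$$
By Helly's theorem, we may assume that the functions $B$ converge pointwise. On compact subsets of the open interval where the limit is positive, (\ref{relaxed}) bounds $\varphi,\chi$ in $H^1$ and $p$ in $L^2$. Along a subsequence they converge weakly, and $\varphi,\chi,k$ converge locally uniformly. Inequality (\ref{relaxed}) is preserved by weak lower semicontinuity. Since the integrand of (\ref{mass}) is nonnegative, Fatou's lemma shows that the limit is a minimizer.

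A configuration on $(b,\infty)$, extended by $B=0$ to $(a,\infty)$, has $\cM_a=\cM_b$. Hence $M(a)\leq M(b)$. A configuration on $(a,\infty)$, restricted to $(b,\infty)$, has $\cM_b=\cM_a+F(b)$. Hence $M(b)\leq M(a)+F(b)$. The last inequality in (\ref{monotone}) holds because $V\geq0$ and $B$ is nondecreasing.
\end{proof}

A minimizer could have a degenerate or singular horizon. The following lemma excludes this wherever $M$ has a positive derivative.

\begin{lemma}\label{lem-regular}
If $M'(a)$ exists and is positive, then every minimizer is a black hole solution with horizon $a$ and charges $(M(a),K)$.
\end{lemma}

\begin{proof}
By (\ref{monotone}),
\begin{equation}\label{positive}
F>0\ \text{ on }(a,\infty),\qquad\liminf_{x\to a}\frac{F(x)}{x-a}\geq M'(a),\qquad B(a+)>0 .
\end{equation}
Thus $\int_a^\infty\cT<\infty$, and $\varphi,\chi,k$ are continuous on $[a,\infty)$.

Let $\lambda=d\log B-\cT\,dx\geq0$, and let $S\subset(a,\infty)$ be a compact interval. Subtracting $\tau\lambda|_S$ from $d\log B$ is admissible for $0\leq\tau\leq1$. As in Lemma \ref{lem-variation}, the derivative of $\cM_a$ at $\tau=0$ is $-\int_SF\,d\lambda$. By minimality and (\ref{positive}), $\lambda=0$. So $B=\exp(-\int_x^\infty\cT)$, and we may vary $\varphi,\chi,p$ freely on compact sets. By Lemma \ref{lem-variation}, the system (\ref{eqF})--(\ref{eqchi}) holds weakly on $(a,\infty)$. Since $F>0$, it holds classically.

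At the horizon, $F$ and $h$ are of class $C^1$, and $F'(a)>0$ by (\ref{positive}). The right-hand sides of (\ref{eqphi}) and (\ref{eqchi}) are therefore continuous at $a$, so $xF\varphi'$ and $xF\chi'$ have limits there. These limits are zero, because $\varphi'$ and $\chi'$ are square integrable. Hence the solution belongs to the class of Lemma \ref{lem-ends}(i), and it is analytic at $a$.

At infinity, $k\to K$, $h$ is bounded, and $x^2+x-F\to M(a)$. Thus (\ref{bc-inf}) holds and $m=M(a)$.
\end{proof}

It remains to show that the minimizers are not all Myers--Perry black holes. Define
\begin{equation}\label{Kstar}
\beta_*=4+\frac{4\sqrt6}{3},\qquad K_*=\frac12\beta_*(\beta_*-1)^{1/2}(\beta_*-2)^{3/2}\approx109.9,
\end{equation}
and $J_*=\pi K_*/4$.

\begin{lemma}\label{lem-extremal}
If $0<K<K_*$, then $M(a_e)<m_e$.
\end{lemma}

\begin{proof}
The extremal Myers--Perry solution is a configuration on $(a_e,\infty)$ with $B(a_e)>0$ and $\cM_{a_e}=m_e$. For $\psi\in C_c^\infty(a_e,\infty)$, perturb it by $\varphi=\tau\psi$ and $p=8\tau x^2h\psi/F$, keeping $\chi$ fixed and equality in (\ref{relaxed}). Then $\cT$, $k$, and $V$ change by $\cO(\tau^2)$. The computation that gave (\ref{variation}) yields
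\begin{equation}\label{second}
\cM_{a_e}=m_e+\frac43\tau^2\int\left(xF\psi'^2-W\psi^2\right)dx+\cO(\tau^4),
\end{equation}
where $W=\frac18BU_{\varphi\varphi}+4x^2h^2/F$ is evaluated on the extremal solution.

Put $\beta=s^3$ and $z=x-a_e$. The condition $\theta=0$ and (\ref{MP-par}) give $\beta>2$ and
$$
a_e=\frac{s(\beta-2)}{2},\qquad K=\frac{\beta}{2}(\beta-1)^{1/2}(\beta-2)^{3/2},\qquad q:=\frac{K^2}{s^2a_e^3}=2s(\beta-1).
$$
In particular, $K<K_*$ is equivalent to $\beta<\beta_*$.

At $z=0$, equation (\ref{eqchi}) gives $V_\chi=0$. So (\ref{eqF}) and (\ref{eqh}) give $F''=B(2+q/a_e)$ and $h'^2=B^2q/(s^2a_e^3)$ there. Also, $\frac18U_{\varphi\varphi}=2s-4/s^2$. Therefore, as $z\to0$,
\begin{align*}
\frac{xF}{Bz^2}&\to\frac{s(3\beta-4)}{2},\\
\frac WB&\to\frac{2(\beta-2)}{s^2}+\frac{16(\beta-1)}{s^2(3\beta-4)}=\frac{2s(3\beta-2)}{3\beta-4}.
\end{align*}
The ratio of the second limit to the first is $\Lambda=4(3\beta-2)/(3\beta-4)^2$. For $\beta>2$, it exceeds $1/4$ precisely when $\beta<\beta_*$.

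The constant $1/4$ in Hardy's inequality is sharp. Hence there is $\psi_0\in C_c^\infty(0,\infty)$ with $\int z^2\psi_0'^2<\Lambda\int\psi_0^2$. For $\psi=\psi_0(z/\ell)$ with small $\ell$, the integral in (\ref{second}) is negative.
\end{proof}

We can now state the global result.

\begin{theorem}\label{thm-global}
Fix $K>0$ and let $m_-=\lim_{a\to0}M(a)$. For almost every $m>m_-$ there is a black hole solution with charges $(m,K)$ that minimizes the mass among all configurations with its horizon area and angular momentum. Its horizon area is the largest among all black hole solutions with charges $(m,K)$.

If $K<K_*$, then $m_-<m_e(K)$, and there is $m_+>m_e(K)$ such that this solution is a black resonator for almost every $m\in(m_-,m_+)$.
\end{theorem}

\begin{proof}
The function $M$ is locally Lipschitz, nondecreasing, and unbounded. It maps the set where $M'$ does not exist or vanishes to a null set. So almost every $m>m_-$ equals $M(a)$ at a point where $M'(a)>0$, and Lemma \ref{lem-regular} provides the solution. Any other black hole solution with these charges and horizon $b$ has $M(b)\leq m$. Since $M(b)>M(a)$ for $b>a$, it follows that $b\leq a$.

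Let $K<K_*$. By Lemma \ref{lem-extremal}, $m_-\leq M(a_e)<m_e$. For $m\leq m_e$, no nondegenerate Myers--Perry black hole has the charges $(m,K)$. For $m>m_e$ there is exactly one, and its horizon $a_+(m)$ tends to $a_e$ as $m\to m_e$. By continuity, $M(a_+(m))<m_e$ for $m$ in some interval $(m_e,m_+)$, and then $a>a_+(m)$. In both cases the minimizer is not a Myers--Perry black hole. By Lemma \ref{lem-unique}, it has $\varphi\not\equiv0$.
\end{proof}

\begin{rem}
The resonators of Theorem \ref{thm-global} have the Killing algebra given in Lemma \ref{lem-killing}, so they are not invariant under the time translation of the boundary. The numerical solutions of \cite{IM} all have $\Omega>1$. We have proved this inequality only for the families of Theorem \ref{thm-exist}. We also do not know whether the exceptional set of masses in Theorem \ref{thm-global} is empty, or whether black resonators can be minimizers for $K\geq K_*$.
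\end{rem}

\end{document}
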